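\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}

\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{question}{Question}

\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

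\numberwithin{equation}{section}

\begin{document}

\title[The exponent $2$ in the elliptic Lehmer problem]{Small points on the square of an elliptic curve and the exponent $2$ in the elliptic Lehmer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on every elliptic curve over a number field, a non-torsion point of degree $D$ has N\'eron--Tate height at least $D^{-2}$, up to a fixed power of $\log D$ and a factor that is polynomial in the height of the curve and the degree of the ground field. The best exponent known for all curves was Masser's exponent $3$, and the conjectured one is $1$. The proof applies a quantitative equidistribution theorem on the square of the curve to suitably chosen unions of Galois orbits.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a number field of degree $d$ with algebraic closure $\Kb$, and let $E$ be an elliptic curve over $K$ with origin $O$ and invariant $j_E$. Set
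\begin{gather*}
 H:=\max\{1,h(j_E)\},
\end{gather*}
where $h$ is the absolute logarithmic Weil height, and let $\hh$ be the {\itshape N\'eron--Tate height} on $E(\Kb)$ attached to the divisor $(O)$. The constants implied by $\ll$ and $\gg$, and those denoted by $c$ and $C$, are positive and {\itshape absolute}. They may change from line to line.

The purpose of this article is to prove that $\hh(P)\ge D^{-2-o(1)}$ for every non-torsion point $P$ of degree $D$ over $K$, with no hypothesis on $E$ or on $P$ (Theorem \ref{th:lehmer}). We deduce this from an equidistribution theorem on $E\times E$ (Theorem \ref{th:equi}), which we state first.

\subsection{Galois stable sets on $E\times E$}
Set $A:=E\times E$ and $\Theta:=(O\times E)+(E\times O)$. The {\itshape degree} of a curve $V$ on $A_{\Kb}$ is $\deg V:=\Theta\cdot V$. An irreducible curve is called {\itshape linear} if it is a translate of an elliptic subgroup of $A_{\Kb}$. For $z=(x,y)\in A(\Kb)$, set $\hh(z):=\hh(x)+\hh(y)$. The {\itshape mean height} and the {\itshape linear concentration} of a non-empty finite subset $Z$ of $A(\Kb)$ are
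\begin{gather*}
 \hh(Z):=\frac{1}{\#Z}\sum_{z\in Z}\hh(z)\quad\text{and}\quad
 \beta(Z):=\sup_{V\text{ linear}}\frac{\#(Z\cap V)}{\#Z\cdot\deg V}.
\end{gather*}

Given an embedding $\sigma:\Kb\to\bC$, we identify $E(\bC)$ with the quotient of $\bC$ by a lattice of covolume $1$, and write $\mu$ for its Haar probability measure. For a smooth function $\phi$ on $A(\bC)$, the norm $\|\phi\|_{C^2}$ is the largest supremum norm of its partial derivatives of order $\le 2$ in the Euclidean coordinates of $\bC^2$.

\subsection{Quantitative equidistribution on $E\times E$}
The equidistribution of small points on abelian varieties is due to Szpiro--Ullmo--Zhang \cite{SUZ}; see also Yuan \cite{Yuan}. Quantitative versions were given by Favre--Rivera-Letelier \cite{FR} on the projective line, by Baker--Petsche \cite{BP} on elliptic curves, and by Yap \cite{Yap} in higher dimension. In the following version the set need not be a single Galois orbit, and its position enters only through its intersections with linear curves. Both features are needed in the application.

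\begin{mainth}\label{th:equi}
Let $Z$ be a $\Gal(\Kb/K)$-stable subset of $A(\Kb)$ of finite cardinality $N\ge 1$, and set $\Lambda:=dH+\log N$. Then for every embedding $\sigma:\Kb\to\bC$ and every smooth function $\phi:A(\bC)\to\bR$,
\begin{multline*}
 \left|\frac{1}{N}\sum_{z\in Z}\phi(\sigma z)-\int_{A(\bC)}\phi\,\rd(\mu\times\mu)\right|\\
 \ll d\,\|\phi\|_{C^2}\,\Lambda^2\sqrt{\hh(Z)+\Lambda\bigl(N^{-1/2}+\beta(Z)\bigr)}.
\end{multline*}
\end{mainth}

\subsection{Application to the elliptic Lehmer problem}
The elliptic Lehmer conjecture predicts a positive answer to the following.

\begin{question}
Is $[K(P):K]\cdot\hh(P)$ bounded away from $0$ on the non-torsion points $P\in E(\Kb)$?
\end{question}

Write $D=[K(P):K]$. After the first polynomial bound of Anderson--Masser \cite{AM}, Masser \cite{Masser} proved in 1989 a lower bound of order $D^{-3}(\log D)^{-2}$ for every $E$. Smaller exponents are known under additional hypotheses.
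\begin{itemize}
 \item When $E$ has complex multiplication, Laurent \cite{Laurent} obtained the exponent $1+o(1)$.
 \item When $j_E$ is not integral, Hindry--Silverman \cite{HS} obtained $2+o(1)$ and David \cite{David} obtained $15/8+o(1)$.
 \item When $E$ has a prime of good supersingular reduction, Mello \cite{Mello} recently obtained $1+o(1)$, with constants depending on that prime. Such a prime exists if $\bQ(j_E)$ has a real embedding (Elkies \cite{Elkies}), but its existence is not known in general.
\end{itemize}
For an arbitrary curve, Masser's exponent $3$ has remained the best one; see the table in \cite[\S 1]{Mello}. Our main result lowers it to $2$.

\begin{mainth}\label{th:lehmer}
There is an absolute constant $c>0$ such that for every elliptic curve $E$ over a number field $K$ of degree $d$ and every non-torsion $P\in E(\Kb)$,
\begin{gather*}
 \hh(P)\ge\frac{c}{D^2\,(dH+\log D)^{24}},\quad\text{where }D=[K(P):K].
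\end{gather*}
\end{mainth}

Theorem \ref{th:lehmer} does not reach the conjectured exponent $1$, so the Question remains open. For a fixed curve in one of the three classes above, the cited bounds are stronger in $D$. What is new is that the exponent $2$ holds for all curves, and uniformly in the curve. We have not tried to optimize the exponent $24$.

The next statement is an immediate consequence. When every elliptic factor has a supersingular prime, the exponent $1+o(1)$ is in \cite{Mello}.

\begin{mainth}\label{th:product}
Let $B$ be an abelian variety over $K$ that is isogenous over $\Kb$ to a product of elliptic curves, and let $\hh_B$ be the N\'eron--Tate height of an ample symmetric line bundle on $B$. Then there is $c_B>0$ such that $\hh_B(P)\ge c_BD^{-2}(\log 3D)^{-24}$ for every non-torsion $P\in B(\Kb)$, where $D=[K(P):K]$.
\end{mainth}

\subsection{The method}
Let $P_1,\ldots,P_D$ be the conjugates of $P$, and let $\be_1,\be_2$ be a basis of the group of continuous characters of $E(\bC)$. We study the sums
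\begin{gather*}
 S(a,b)=\sum_{i=1}^D\be_1(aP_i)\,\be_2(bP_i),\qquad |a|,|b|<R.
\end{gather*}
Once $R$ is somewhat larger than $\sqrt{D}$, the positivity of the Fej\'er kernel forces their mean square over $(a,b)\neq(0,0)$ to be $\gg D$. On the other hand, $S(a,b)$ is the sum of {\itshape one fixed} character of $A(\bC)$ over the Galois orbit of $(aP,bP)$. Uniting the orbits for which $S(a,b)$ has roughly the same argument, we get a Galois stable set of about $DR^2$ points with discrepancy about $D^{-1/2}$. By Theorem \ref{th:equi}, this is possible only if $R^2\hh(P)$ is at least about $1/D$.

For Theorem \ref{th:equi}, we take a small section for a perturbed metric as in \cite{SUZ}, and we allow it to vanish on $Z$. The task is then to bound its multiplicities on $Z$. The genus formula controls the singularities of each component of its divisor. The {\itshape number} of non-linear components of small degree is controlled arithmetically, because each of them contributes a definite amount to the height of the divisor.

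\subsection{Plan of the article}
Section \ref{sec:background} collects standard facts, and Section \ref{sec:energy} contains the energy estimates on $E$. In Section \ref{sec:slices} we bound from below the heights of the slices of a non-linear curve. In Section \ref{sec:auxiliary} we construct and study the auxiliary divisor. Theorem \ref{th:equi} is proved in Section \ref{sec:equi}, and Theorems \ref{th:lehmer} and \ref{th:product} in Section \ref{sec:lehmer}.

\section{Background on local heights, adelic metrics, and curves}\label{sec:background}

\begin{notation}
The letter $k$ denotes a finite Galois extension of $K$ over which $E$ has split semistable reduction. We enlarge it so that the finitely many points under discussion are $k$-rational. For a place $v$ of $k$, the absolute value $|\cdot|_v$ extends the usual one of $\bQ$, and
\begin{gather*}
 n_v:=[k_v:\bQ_v]/[k:\bQ],\qquad J_v:=\log\max\{1,|j_E|_v\}.
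\end{gather*}
Thus the $n_v$ above each place of $\bQ$ add up to $1$, and $\sum_vn_vJ_v\le H$.
\end{notation}

\subsection{Local heights}
Let $\lambda_v$ be the N\'eron local height on $E(\overline{k}_v)\setminus\{O\}$, normalized as in \cite[Chapter VI]{Silverman}. It is invariant under extension of $k$, and
\begin{gather}
 \hh(y)=\sum_vn_v\lambda_v(y)\quad\text{for every }y\in E(k)\setminus\{O\}.\label{eq:decomposition}
\end{gather}
For the next two facts, see \cite[Chapters V and VI]{Silverman}.

\begin{fact}[infinite places]\label{fact:infinite}
Let $v$ be infinite. Then $E(\overline{k}_v)\cong\bC/\Omega$, where $\Omega=(\bZ+\bZ\tau)/\sqrt{\im\tau}$, the point $\tau$ lies in the standard fundamental domain, and $\im\tau\ll 1+J_v$. The dual lattice $\Omega^*$ for the Euclidean inner product is a rotation of $\Omega$. Hence its shortest non-zero vectors have length $(\im\tau)^{-1/2}$, and it has a basis $\chi_1,\chi_2$ with $|\chi_i|^2\ll 1+J_v$. For $\chi\in\Omega^*$, set $\be_\chi(y):=\exp(2\pi i\langle\chi,y\rangle)$. The function $\lambda_v$ has mean $0$ and Laplacian $2\pi(1-\delta_O)$, so that its Fourier series is
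\begin{gather*}
 \sum_{\chi\in\Omega^*\setminus\{0\}}\frac{\be_\chi}{2\pi|\chi|^2}.
\end{gather*}
\end{fact}

\begin{fact}[finite places]\label{fact:finite}
Let $v$ be finite. The formal group parameter $\xi$ of a minimal equation identifies the kernel of reduction $E_1\subset E(\overline{k}_v)$ with the open unit disk. Set $\iota_v:=-\log|\xi|_v$ on $E_1$ and $\iota_v:=0$ elsewhere. If $J_v=0$, then $\lambda_v=\iota_v$. If $J_v>0$, then the Tate uniformization gives a surjective homomorphism $\theta:E(\overline{k}_v)\to\bQ/\bZ$, each fiber of which is a union of infinitely many cosets of $E_1$, such that
\begin{gather*}
 \lambda_v=\iota_v+\tfrac{1}{2}J_v\cdot B_2\circ\theta.
\end{gather*}
Here $B_2$ is the second periodic Bernoulli function. It is continuous, has mean $0$ and non-negative Fourier coefficients, and satisfies $B_2(0)=1/6$.
\end{fact}

\begin{fact}[{\cite[Chapter 11, \S 1]{LangFund}}]\label{fact:neron}
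If a rational function $f$ on $E$ has divisor $\sum_im_i(y_i)$, then $\log|f(y)|_v+\sum_im_i\lambda_v(y-y_i)$ is independent of $y$.
\end{fact}

Fix a Weierstrass equation of $E$ over $K$, with discriminant $\Delta_E$ and invariant differential $\alpha$. Let $\rho_v$ be $|\alpha/\rd u|_v$ for infinite $v$, where $u$ is the coordinate on $\bC/\Omega$, and the value of $|\alpha/\rd\xi|_v$ at $O$ for finite $v$. Since $\Delta_E\alpha^{12}$ does not depend on the equation, $\log(|\Delta_E|_v\rho_v^{12})$ equals $-J_v$ for finite $v$. For infinite $v$ it equals $\log((\im\tau)^6|\Delta(\tau)|)\ge-C(1+J_v)$, where $\Delta$ is the modular discriminant. The product formula therefore gives
\begin{gather}
 \sum_vn_v\log\rho_v\ge-CH.\label{eq:rho}
\end{gather}

\subsection{Adelic metrics and small sections}
We metrize $\cO_E(O)$ by $\|1\|_v=e^{-\lambda_v}$. Up to constant factors whose weighted product is $1$, this is the canonical adelic metric. Let $\overline{L}$ be $L:=\cO_A(\Theta)$ with the product metric. It is ample and semipositive in the sense of Zhang \cite{Zhang}, its curvature at an infinite place is the Euclidean K\"ahler form of $\bC^2$, and its arithmetic self-intersection number is $\overline{L}^3=0$. For every $z\in A(k)$ and every non-zero $k$-rational element $s$ of the fiber of $L^{\otimes\nu}$ at $z$,
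\begin{gather}
 \sum_vn_v\log\|s\|_v=-\nu\,\hh(z).\label{eq:heightfiber}
\end{gather}

The following combination of the arithmetic Hilbert--Samuel formula and Minkowski's theorem is the only deep result that we use.

\begin{theorem}[{Zhang \cite[\S 1]{Zhang}; see also \cite[\S 3]{Yuan}}]\label{th:zhang}
Let $X$ be a projective variety of dimension $n$ over $K$, and let $\overline{M}$ be an ample line bundle $M$ with a semipositive adelic metric. Set $h_{\overline{M}}(X):=\overline{M}^{n+1}/((n+1)\,d\,M^n)$. Then for every $\eta>0$, there are $\nu\ge 1$ and a non-zero $F\in H^0(X,M^{\otimes\nu})$ such that $\log\sup\|F\|_v\le 0$ for every finite $v$ and $\log\sup\|F\|_v\le\nu(\eta-h_{\overline{M}}(X))$ for every infinite $v$.
\end{theorem}

\subsection{A lemma on curves in $A$}

\begin{lemma}\label{th:curves}
Let $V$ be an irreducible curve on $A_{\Kb}$.
\begin{enumerate}
 \item[(i)] For every set $Z$ of $N$ points, $\sum_{z\in Z}\mult_zV\le N+\sqrt{N}\deg V$.
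 \item[(ii)] If $V$ is not linear, then the group $G$ of translations preserving $V$ is finite, of order at most $(\deg V)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hodge index theorem gives $V^2\le(\deg V)^2/2$. The arithmetic genus of $V$ is $1+V^2/2$ and its geometric genus is at least $1$. Hence, with $m_z=\mult_zV$,
\begin{gather*}
 \sum_{z\in V}(m_z-1)^2\le\sum_{z\in V}m_z(m_z-1)\le V^2,
\end{gather*}
and (i) follows by the Cauchy--Schwarz inequality.

The same comparison of genera shows that on any abelian surface, an irreducible curve of self-intersection $0$ is smooth of genus $1$, and so is a translate of an elliptic subgroup. Now let $V$ be non-linear. Then $G$ is finite, and $V/G\subset A/G$ is not such a translate. Hence $V^2=\#G\cdot(V/G)^2\ge\#G$.
\end{proof}

\section{Energies of finite subsets of $E$}\label{sec:energy}

For a finite subset $W$ of $E(k)$ and a place $v$ of $k$, set
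\begin{gather*}
 I_v(W):=\sum_{y,y'\in W:\,y\neq y'}\lambda_v(y-y').
\end{gather*}
The following estimates are known. Part (iii) is Elkies' heat kernel argument \cite[Chapter VI, \S 5]{LangArakelov}, with the Fourier terms retained as in \cite{BP}. We give the short proof.

\begin{lemma}\label{th:energy}
Let $W\subset E(k)$ consist of $n\ge 1$ points.
\begin{enumerate}
 \item[(i)] $\sum_vn_vI_v(W)\le 2n\sum_{y\in W}\hh(y)$.
 \item[(ii)] For every finite $v$, $I_v(W)\ge-nJ_v/12$.
 \item[(iii)] For every infinite $v$ and every $T\ge\max\{n,2\}$,
 \begin{gather*}
  I_v(W)\ge c\sum_{\chi\in\Omega^*:\,0<|\chi|^2\le T}\frac{1}{|\chi|^2}\Bigl|\sum_{y\in W}\be_\chi(y)\Bigr|^2-Cn(J_v+\log T).
 \end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:decomposition}, the left hand side of (i) equals
\begin{gather*}
 \sum_{y,y'\in W}\hh(y-y')=2n\sum_{y\in W}\hh(y)-2\hh\Bigl(\sum_{y\in W}y\Bigr).
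\end{gather*}
For (ii), we use $\iota_v\ge 0$ and, when $J_v>0$, the inequality $\sum_{y,y'}B_2(\theta(y)-\theta(y'))\ge 0$, whose diagonal terms add up to $n/6$.

For (iii), let $\kappa_s=\sum_\chi e^{-4\pi^2s|\chi|^2}\be_\chi\ge 0$ be the heat kernel on $\bC/\Omega$, and set $\lambda^{(s)}:=\lambda_v*\kappa_s$. Then $\partial_s\lambda^{(s)}=2\pi(1-\kappa_s)\le 2\pi$, so that $\lambda_v\ge\lambda^{(s)}-2\pi s$ outside $O$. For $s=1/(4\pi^2T)$, this gives
\begin{gather*}
 I_v(W)\ge\sum_{\chi\neq 0}\frac{e^{-|\chi|^2/T}}{2\pi|\chi|^2}\Bigl|\sum_{y\in W}\be_\chi(y)\Bigr|^2-n\lambda^{(s)}(O)-n.
\end{gather*}
The number of non-zero $\chi\in\Omega^*$ with $|\chi|\le r$ is $\ll r\sqrt{\im\tau}+r^2$, and is $0$ if $r<(\im\tau)^{-1/2}$. A dyadic summation yields $\lambda^{(s)}(O)\ll\im\tau+\log T\ll J_v+\log T$.
\end{proof}

\section{Heights of the slices of a non-linear curve}\label{sec:slices}

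Let $Y$ be an effective divisor on $A_{\Kb}$, and let $x\in E(\Kb)$ be such that $x\times E$ is not a component of $Y$. The {\itshape slice} $Y_x$ is the pullback of $Y$ under $y\mapsto(x,y)$. Writing $Y_x=\sum_i(y_i)$, we set
\begin{gather*}
 \eta_Y(x):=\sum_i\hh(y_i)\ge 0.
\end{gather*}
This quantity is additive in $Y$.

Fix $N\ge 1$, and set $\Lambda:=dH+\log N$ and $X:=C_1\Lambda$, where $C_1$ is a sufficiently large absolute constant. Let $Q$ be the product of all primes in $[X,2X]$. For a prime $\ell>2X$, set
\begin{gather*}
 T_\ell:=E[Q\ell]\setminus E[Q].
\end{gather*}
This is a Galois stable union of cosets of $E[Q]$, and the order of each of its points is divisible by $\ell$. Under any complex embedding, $T_\ell$ equidistributes to $\mu$ as $\ell\to\infty$.

The following is an effective Bogomolov estimate in terms of slices. The idea of translating a subvariety by torsion points that are $p$-adically close to the origin is due to Amoroso--David \cite{AD} for tori and to Galateau \cite{Galateau} for abelian varieties. We combine it with Lemma \ref{th:energy} to get a statement that is uniform in $E$.

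\begin{proposition}\label{th:bogomolov}
Let $V$ be a non-linear irreducible curve on $A_{\Kb}$ with $\deg V\le N$. Then for every prime $\ell$ that is large enough in terms of $V$,
\begin{gather*}
 \frac{1}{\#T_\ell}\sum_{x\in T_\ell}\eta_V(x)\gg\Lambda^{-3}.
\end{gather*}
\end{proposition}

\begin{proof}
{\itshape Choice of a prime.} If $j_E$ is non-integral at a place of $K$ above a prime $p$, then that place contributes at least $(\log p)/d$ to $h(j_E)$. So the sum of $\log p$ over these primes is at most $dH$. By Lemma \ref{th:curves}(ii), the sum of $\log p$ over the primes dividing the order of the stabilizer of $V$ is at most $2\log N$. For $C_1$ large, $\log Q\ge X/2>2\Lambda$. Hence we can fix a prime $p\in[X,2X]$ such that $j_E$ is integral at all places above $p$ and the $p^4$ curves $V+t$, $t=(t_1,t_2)\in A[p]$, are distinct.

{\itshape Choice of $\ell$.} Let $k_0$ be a finite extension of $K$ over which $V$ is defined and $E$ has good reduction above $p$. At each place of $k_0$ above $p$, let $\cE$ be the smooth proper model of $E$, and let $\cV$ be the closure of $V$ in $\cE\times\cE$. This is an effective Cartier divisor, flat over the base. Its special fiber contains $\tilde{x}\times\widetilde{E}$ for only finitely many geometric points $\tilde{x}$ of the reduction $\widetilde{E}$, and each of these points has finite order. The reduction of a point of $T_\ell$ has order divisible by $\ell$. So for $\ell$ large, no point of $T_\ell$ reduces to such an $\tilde{x}$ at any place above $p$.

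Next, $V$ is not a fiber of the first projection, so its slices have degree $r$ with $1\le r\le N$. The curve $\bigcup_{t\in A[p]}(V+t)$ is reduced, and hence is \'etale over the first factor outside finitely many fibers. So for $\ell$ large and every $x\in T_\ell$, the slices $(V+t)_x$ are reduced and pairwise disjoint.

Fix such an $\ell$ and an $x\in T_\ell$. Let $W$ be the union of these slices, which has $n=p^4r$ points. Since $(V+t)_x$ is the translate of $V_{x-t_1}$ by the torsion point $t_2$,
\begin{gather}
 \sum_{y\in W}\hh(y)=p^2\sum_{t_1\in E[p]}\eta_V(x+t_1).\label{eq:heightW}
\end{gather}

{\itshape The energy above $p$.} Take $k\supset k_0$ so that $x$ and all points of $E[p]$ and of $W$ are $k$-rational. Let $v$ be a place of $k$ above $p$, with valuation ring $\cO_v$ and uniformizer $\varpi$. For distinct $y,y'\in\cE(\cO_v)$, the number $\lambda_v(y-y')$ is $-\log|\varpi|_v$ times the intersection number of these two sections. From $[p]^*(O)=\sum_{u\in E[p]}(u)$ on $\cE$, we get $\lambda_v(py)=\sum_{u\in E[p]}\lambda_v(y-u)$. Letting $y\to O$, we obtain
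\begin{gather}
 \sum_{u\in E[p]\setminus\{O\}}\lambda_v(u)=\log p.\label{eq:torsionsum}
\end{gather}

Let $\cW_t$ be the pullback of $\cV+t$ to $\cE$ under $y\mapsto(x,y)$. Since $x-t_1\in T_\ell$, the divisor $\cW_t$ does not contain the special fiber. It is thus the sum of the $r$ sections extending the points of $(V+t)_x$, and it is finite and flat of degree $r$ over $\cO_v$.

Let $u\in E[p]\setminus\{O\}$ and $0\le i<p$, and set $t':=t+(u,iu)$. Define the integer $m\ge 0$ by $\lambda_v(u)=-m\log|\varpi|_v$. Then $t\equiv t'$ modulo $\varpi^m$, so $\cW_t$ and $\cW_{t'}$ coincide as closed subschemes modulo $\varpi^m$. Their intersection therefore has length at least $rm$, that is,
\begin{gather*}
 \sum_{y\in(V+t)_x}\ \sum_{y'\in(V+t')_x}\lambda_v(y-y')\ge r\lambda_v(u).
\end{gather*}
Distinct triples $(t,u,i)$ give distinct ordered pairs $(t,t')$, and all terms of $I_v(W)$ are non-negative. Summing and using \eqref{eq:torsionsum}, we find
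\begin{gather*}
 I_v(W)\ge p^4\cdot p\cdot r\log p=np\log p.
\end{gather*}

{\itshape Conclusion.} At all other places we use Lemma \ref{th:energy}(ii) and (iii), with $T=n$. Then Lemma \ref{th:energy}(i) gives
\begin{gather*}
 2\sum_{y\in W}\hh(y)\ge p\log p-C\bigl(H+\log(p^4N)\bigr)\ge\tfrac{1}{2}p\log p,
\end{gather*}
where the last inequality holds for $C_1$ large because $p\ge C_1\Lambda$. By \eqref{eq:heightW}, the mean of $\eta_V$ over $x+E[p]$ is at least $(\log p)/(4p^3)\gg\Lambda^{-3}$. Since $T_\ell$ is a union of cosets of $E[p]$, the proposition follows.
\end{proof}

\section{An auxiliary divisor and its multiplicities}\label{sec:auxiliary}

In this section we assume that $K$ is totally imaginary. Fix an embedding $\sigma:\Kb\to\bC$. Let $v_0$ be the place of $K$ that it induces, whose weight is $w:=2/d$. Fix also a smooth function $\phi:A(\bC)\to\bR$ such that
\begin{gather}
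 \|\phi\|_{C^2}\le 1\quad\text{and}\quad\int_{A(\bC)}\phi\,\rd(\mu\times\mu)=0.\label{eq:normalized}
\end{gather}
Each place $v$ of $k$ above $v_0$ is induced by a unique embedding $\sigma_v:k\to\bC$ extending $\sigma|_K$, and we set $\phi_v:=\phi\circ\sigma_v$. For the other infinite places, set $\phi_v:=0$.

\subsection{Construction}

\begin{lemma}\label{th:section}
There is an absolute constant $\epsilon_0\in(0,1)$ such that for every $\epsilon\in(0,\epsilon_0]$, there are $\nu\ge 1$ and a non-zero $F\in H^0(A,L^{\otimes\nu})$ satisfying
\begin{gather}
 \log\|F\|_v\le
 \begin{cases}
  0 & \text{if $v$ is finite},\\
  \nu(C\epsilon^2-\epsilon\phi_v) & \text{if $v$ is infinite}
 \end{cases}\label{eq:small}
\end{gather}
everywhere on $A(\overline{k}_v)$.
\end{lemma}

\begin{proof}
Let $\overline{L}_\epsilon$ be obtained from $\overline{L}$ by multiplying the metric at $v_0$ by $e^{\epsilon\phi}$. The curvature of $\overline{L}$ is the Euclidean K\"ahler form, so $\overline{L}_\epsilon$ is semipositive when $\epsilon$ is below an absolute constant.

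Expand $\overline{L}_\epsilon^3$ as a cubic polynomial in $\epsilon$. The constant term is $\overline{L}^3=0$. The linear term is a multiple of $\int\phi\,c_1(\overline{L})^2$, which vanishes by \eqref{eq:normalized}. The other two coefficients are absolute multiples of $\int\phi\,dd^c\phi\wedge c_1(\overline{L})$ and $\int\phi\,(dd^c\phi)^2$, and so are bounded. Hence $h_{\overline{L}_\epsilon}(A)\ge-C\epsilon^2$, and Theorem \ref{th:zhang} with $\eta=\epsilon^2$ provides $F$.
\end{proof}

For the rest of this section, fix $\epsilon$, $\nu$, and $F$ as in Lemma \ref{th:section}. Let $Y=\sum_Ve_VV$ be the divisor of $F$, decomposed into irreducible curves over $\Kb$. Then
\begin{gather}
 \sum_Ve_V\deg V=\nu\,\Theta^2=2\nu.\label{eq:degree}
\end{gather}

\subsection{A lower bound for the multiplicities}
For $z\in A(\Kb)$, let $\overline{\phi}(z)$ be the mean of $\phi\circ\sigma$ over the $\Gal(\Kb/K)$-orbit of $z$. Then $\sum_{v\mid\infty}n_v\phi_v(z)=w\,\overline{\phi}(z)$.

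\begin{lemma}\label{th:jet}
For every $z\in A(\Kb)$,
\begin{gather*}
 w\,\epsilon\,\overline{\phi}(z)\le\hh(z)+C\epsilon^2+\frac{\mult_zY}{\nu}\Bigl(\log\frac{1}{\epsilon}+CH\Bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Set $m:=\mult_zY\ge 0$. The leading Taylor term of $F$ at $z$ is a non-zero $k$-rational element of $L^{\otimes\nu}|_z\otimes\operatorname{Sym}^mT_z^*A$. Write it as $\sum_is_i\otimes\alpha_1^i\alpha_2^{m-i}$, where $\alpha_1,\alpha_2$ are the pullbacks of $\alpha$ from the two factors, and let $s$ be a non-zero $s_i$.

Let $v$ be finite. By Fact \ref{fact:finite}, $\lambda_v$ is constant on every coset of $E_1$ other than $E_1$, and $\lambda_v+\log|\xi|_v$ is constant on $E_1$. Hence on the open unit bidisk $z+E_1\times E_1$, the bundle $L^{\otimes\nu}$ has an analytic frame of constant norm. By \eqref{eq:small} and the non-archimedean Cauchy estimate,
\begin{gather*}
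 \log\|s\|_v\le-m\log\rho_v.
\end{gather*}

Let $v$ be infinite. The pullback of $L^{\otimes\nu}$ under $\bC^2\ni u\mapsto z+u$ has a holomorphic frame of norm $\exp(-\pi\nu(|u_1|^2+|u_2|^2)/2)$. On the bidisk $|u_1|,|u_2|\le\epsilon$, this norm is at least $\exp(-\pi\nu\epsilon^2)$, and $\phi_v$ differs from $\phi_v(z)$ by at most $C\epsilon$. By \eqref{eq:small} and the Cauchy estimate,
\begin{gather*}
 \log\|s\|_v\le\nu\bigl(C\epsilon^2-\epsilon\phi_v(z)\bigr)+m\log\frac{1}{\epsilon}-m\log\rho_v.
\end{gather*}
Summing over all $v$ with the weights $n_v$, and using \eqref{eq:heightfiber} and \eqref{eq:rho}, we get the lemma.
\end{proof}

\subsection{An upper bound for the multiplicities}
Fix $N\ge 1$, and let $\Lambda$ and $T_\ell$ be as in Section \ref{sec:slices}.

\begin{lemma}\label{th:count}
The sum of the $e_V$ over the non-linear components $V$ of $Y$ with $\deg V\le N$ is $\ll\Lambda^3\epsilon^2\nu$.
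\end{lemma}

\begin{proof}
Let $x$ be a torsion point such that $x\times E$ is not a component of $Y$, and write $Y_x=\sum_{i=1}^\nu(y_i)$. By Fact \ref{fact:neron}, for every $v$ the number
\begin{gather*}
 \gamma_v:=\log\|F(x,y)\|_v+\sum_i\lambda_v(y-y_i)
\end{gather*}
is independent of $y$. Taking for $y$ a torsion point different from all the $y_i$, we see from \eqref{eq:heightfiber} and \eqref{eq:decomposition} that $\sum_vn_v\gamma_v=\eta_Y(x)$.

We claim that $\gamma_v\le 0$ for finite $v$. By \eqref{eq:small}, $\gamma_v\le\sum_i\lambda_v(y-y_i)$ for every $y\in E(\overline{k}_v)$ outside the cosets $y_i+E_1$. If $J_v=0$, then this sum is $0$. If $J_v>0$, then it equals $\frac{1}{2}J_v\sum_iB_2(\theta(y)-\theta(y_i))$, and $\theta(y)$ can be any element of $\bQ/\bZ$. The infimum of the sum is then $\le 0$, since $B_2$ is continuous of mean $0$. This proves the claim.

For infinite $v$, integrating in $y$ gives $\gamma_v=\int\log\|F(x,\cdot)\|_v\,\rd\mu$. So by \eqref{eq:small},
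\begin{gather*}
 \eta_Y(x)\le\nu\Bigl(C\epsilon^2-\epsilon\sum_{v\mid\infty}n_v\int\phi_v(x,\cdot)\,\rd\mu\Bigr).
\end{gather*}
We average this over $x\in T_\ell$. As $\ell\to\infty$, the mean of the sum over $v$ tends to $w\int\phi\,\rd(\mu\times\mu)=0$. Hence for $\ell$ large, the mean of $\eta_Y$ over $T_\ell$ is $\ll\epsilon^2\nu$. Since $\eta_Y=\sum_Ve_V\eta_V$ and all the terms are non-negative, Proposition \ref{th:bogomolov} completes the proof.
\end{proof}

\begin{proposition}[zero estimate]\label{th:zero}
For every set $Z\subset A(\Kb)$ of $N$ points,
\begin{gather*}
 \frac{1}{N}\sum_{z\in Z}\frac{\mult_zY}{\nu}\ll\Lambda^3\epsilon^2+N^{-1/2}+\beta(Z).
\end{gather*}
\end{proposition}

\begin{proof}
Linear curves are smooth, and for the other curves we have Lemma \ref{th:curves}(i). Hence for every component $V$ of $Y$,
\begin{gather*}
 \frac{1}{N}\sum_{z\in Z}\mult_zV\le
 \begin{cases}
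  \beta(Z)\deg V & \text{if $V$ is linear},\\
  2N^{-1/2}\deg V & \text{if $V$ is non-linear, }\deg V>\sqrt{N},\\
  2 & \text{if $V$ is non-linear, }\deg V\le\sqrt{N}.
 \end{cases}
\end{gather*}
Multiply by $e_V$ and sum over $V$, using \eqref{eq:degree} in the first two cases and Lemma \ref{th:count} in the third.
\end{proof}

\section{Proof of Theorem \ref{th:equi}}\label{sec:equi}

Replacing $K$ by $K(\sqrt{-1})$ keeps $Z$ Galois stable and at most doubles $d$, so we may assume that $K$ is totally imaginary. We may also assume \eqref{eq:normalized}. Set
\begin{gather*}
 M:=\hh(Z)+\Lambda\bigl(N^{-1/2}+\beta(Z)\bigr).
\end{gather*}
The assertion is trivial if $M\ge 1$. Otherwise, we apply Section \ref{sec:auxiliary} with $\epsilon:=\epsilon_0\sqrt{M}/\Lambda^2$. Since $M\ge N^{-1/2}$, we have $\log(1/\epsilon)+CH\ll\Lambda$.

As $Z$ is Galois stable, $\overline{\phi}$ and $\phi\circ\sigma$ have the same mean over $Z$. Averaging Lemma \ref{th:jet} over $Z$ and using Proposition \ref{th:zero}, we get
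\begin{gather*}
 \frac{w\,\epsilon}{N}\sum_{z\in Z}\phi(\sigma z)\le C(M+\Lambda^4\epsilon^2)\le CM.
\end{gather*}
Thus the mean of $\phi\circ\sigma$ over $Z$ is at most $Cd\Lambda^2\sqrt{M}$. The same bound holds for $-\phi$. \qed

\section{Proofs of Theorems \ref{th:lehmer} and \ref{th:product}}\label{sec:lehmer}

Let $P\in E(\Kb)$ be a non-torsion point of degree $D$ over $K$.

\subsection{A reduction and the choice of parameters}
In proving Theorem \ref{th:lehmer}, we may assume that
\begin{gather}
 \text{no two distinct conjugates of $P$ differ by a torsion point}.\label{eq:distinct}
\end{gather}
Indeed, let $G_0\subset G_1$ be the stabilizers in $\Gal(\Kb/K)$ of $P$ and of its class modulo torsion, respectively. Set $e:=[G_1:G_0]$ and $P':=\sum_{g\in G_1/G_0}gP$. Then $P'$ is fixed by $G_1$, and $P'-eP$ is torsion. So $P'$ has degree $D/e$, satisfies \eqref{eq:distinct}, and has height $e^2\hh(P)$. The bound for $P'$ therefore implies the bound for $P$.

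Let $P_1,\ldots,P_D$ be the conjugates of $P$. With a sufficiently large absolute constant $\Lambda_0$, set
\begin{gather*}
 \Lambda:=\max\{\Lambda_0,\,dH+\log D\},\qquad R:=\lceil\Lambda^9\sqrt{D}\rceil,\qquad U:=\sqrt{R/\Lambda^3}.
\end{gather*}
Then $\log R\ll\Lambda$. It suffices to prove
\begin{gather}
 \Lambda^6DR^2\,\hh(P)\gg 1,\label{eq:goal}
\end{gather}
and for this we may assume that
\begin{gather}
 DR^2\,\hh(P)\le 1.\label{eq:assumption}
\end{gather}

Since $\sum_vn_vJ_v\le H$, there is an embedding $\sigma:\Kb\to\bC$ whose place $v_0$ on $K$ satisfies $J_{v_0}\le H$. We regard $E(\Kb)$ as a subset of $\bC/\Omega$ through $\sigma$. By Fact \ref{fact:infinite}, $\Omega^*$ has a basis $\chi_1,\chi_2$ with $|\chi_i|^2\ll H$. For $(a,b)\in\bZ^2$, set
\begin{gather}
 S(a,b):=\sum_{i=1}^D\be_{a\chi_1+b\chi_2}(P_i)=\sum_{i=1}^D\be_{\chi_1}(aP_i)\,\be_{\chi_2}(bP_i).\label{eq:sum}
\end{gather}

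Let $\mathcal{B}$ be the set of $(a,b)\in\bZ^2\setminus\{(0,0)\}$ with $|a|,|b|<R$. Each element of $\mathcal{B}$ is uniquely $n(a',b')$ with $1\le n<R$ and $a',b'$ coprime. Let $\mathcal{B}_1$ consist of the elements with $\max\{|a'|,|b'|\}\le U$, and set $\mathcal{B}_2:=\mathcal{B}\setminus\mathcal{B}_1$.

\subsection{Estimates of the sums $S(a,b)$}
The first estimate is the classical Fej\'er kernel bound from the theory of irregularities of distribution (cf.\ \cite[Chapter 5]{Montgomery}).

\begin{lemma}\label{th:fejer}
$\sum_{\mathcal{B}}|S(a,b)|^2\ge DR^2/2$.
\end{lemma}

\begin{proof}
The function
\begin{gather*}
 \Phi:=\sum_{|a|,|b|<R}\Bigl(1-\frac{|a|}{R}\Bigr)\Bigl(1-\frac{|b|}{R}\Bigr)\be_{a\chi_1+b\chi_2}
\end{gather*}
is non-negative, and $\Phi(O)=R^2$. Hence
\begin{gather*}
 D^2+\sum_{\mathcal{B}}|S(a,b)|^2\ge\sum_{i,i'}\Phi(P_i-P_{i'})\ge DR^2.
\end{gather*}
It remains to note that $R^2\ge 2D$.
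\end{proof}

The contribution of $\mathcal{B}_1$ is controlled on $E$ itself.

\begin{lemma}\label{th:first}
$\sum_{\mathcal{B}_1}|S(a,b)|^2\ll DR^2/\Lambda$.
\end{lemma}

\begin{proof}
For $1\le n<R$, the set $W=\{nP_1,\ldots,nP_D\}$ has $D$ points by \eqref{eq:distinct}. It is Galois stable, so $I_v(W)$ is the same at all places $v$ above $v_0$. These places have total weight at least $1/d$.

If $\max\{|a'|,|b'|\}\le U$, then $|a'\chi_1+b'\chi_2|^2\le CHU^2$. We apply Lemma \ref{th:energy} with $T=2D+CHU^2$, for which $\log T\ll\Lambda$, and keep the Fourier terms only above $v_0$. With \eqref{eq:assumption}, this gives
\begin{gather*}
 \frac{1}{dHU^2}\sum_{0<\max\{|a'|,|b'|\}\le U}|S(na',nb')|^2\ll D^2n^2\hh(P)+D\Lambda\ll D\Lambda.
\end{gather*}
Summing over $n$, we get $\sum_{\mathcal{B}_1}|S(a,b)|^2\ll RU^2D\Lambda^2=DR^2/\Lambda$.
\end{proof}

For $\mathcal{B}_2$ we pass to $A$. Let $\mathcal{B}_2^+$ contain exactly one element of each pair $\pm(a,b)$ in $\mathcal{B}_2$. For a non-empty subset $\mathcal{J}$ of $\mathcal{B}_2^+$, consider the Galois stable set
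\begin{gather*}
 Z_{\mathcal{J}}:=\{(aP_i,bP_i):(a,b)\in\mathcal{J},\ 1\le i\le D\}.
\end{gather*}

\begin{lemma}\label{th:configuration}
We have $\#Z_{\mathcal{J}}=D\cdot\#\mathcal{J}$, $\hh(Z_{\mathcal{J}})\le 2R^2\hh(P)$, and
\begin{gather*}
 \beta(Z_{\mathcal{J}})\le\frac{1}{\#\mathcal{J}}\Bigl(\frac{4R}{D}+\frac{R}{U^3}\Bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that $(aP_i,bP_i)=(\tilde{a}P_{i'},\tilde{b}P_{i'})$. Then $P_i$ and $P_{i'}$ are proportional in $E(\Kb)\otimes\bQ$. They have the same positive height, so $(\tilde{a},\tilde{b})=\pm(a,b)$. The sign is $+$ by the choice of $\mathcal{B}_2^+$, and then $i=i'$ by \eqref{eq:distinct}. This proves the first assertion, and the second is clear.

Let $V$ be a translate of an elliptic subgroup $V_0$ of $A_{\Kb}$, and let $q:A_{\Kb}\to E':=A_{\Kb}/V_0$ be the quotient map, so that $q(V)$ is a point. Define $\psi_{a,b}:E_{\Kb}\to E'$ by $\psi_{a,b}(y):=q(ay,by)$. Then $\deg\psi_{a,b}$ is a quadratic form in $(a,b)$. If $(aP_i,bP_i)\in V$, then $\psi_{a,b}(P_i)=q(V)$, and so
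\begin{gather}
 (\deg\psi_{a,b})\cdot\hh(P)=\hh_{E'}(q(V)).\label{eq:conic}
\end{gather}

Suppose first that $q(V)$ is non-torsion. Then \eqref{eq:conic} is a non-trivial polynomial equation of degree $\le 2$ in $(a,b)$, so it has at most $4R$ solutions in $\mathcal{B}$. For each solution, $\psi_{a,b}$ is an isogeny, so by \eqref{eq:distinct} at most one $i$ is possible. Hence $\#(Z_{\mathcal{J}}\cap V)/\deg V\le 4R$.

Suppose next that $q(V)$ is torsion and that $V$ contains $(aP_i,bP_i)$, where $(a,b)=n(a',b')\in\mathcal{J}$. Then $\psi_{a,b}=0$ by \eqref{eq:conic}, so $V=V_0=\{(a'y,b'y):y\in E\}$. This curve determines $\pm(a',b')$, and its degree is $a'^2+b'^2>U^2$. Moreover $n<R/U$. Hence $\#(Z_{\mathcal{J}}\cap V)/\deg V\le DR/U^3$.

Dividing the two bounds by $D\cdot\#\mathcal{J}$, we get the last assertion.
\end{proof}

\begin{lemma}\label{th:second}
$\sum_{\mathcal{B}_2}|S(a,b)|^2\ll DR^2\bigl(\Lambda^6DR^2\hh(P)+1/\Lambda\bigr)$.
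\end{lemma}

\begin{proof}
Since $|S(-a,-b)|=|S(a,b)|$, it suffices to sum over $\mathcal{B}_2^+$. Arrange the numbers $|S(a,b)|$, $(a,b)\in\mathcal{B}_2^+$, as $s_1\ge s_2\ge\cdots$. There are at most $2R^2$ of them.

Fix an index $m$. Among the first $m$ pairs, we can find a subset $\mathcal{J}$ with $\#\mathcal{J}\ge m/4$ and a fourth root of unity $\zeta$ such that $\re(\zeta S(a,b))\ge s_m/\sqrt{2}$ for every $(a,b)\in\mathcal{J}$. The function
\begin{gather*}
 \phi(x,y):=\re\bigl(\zeta\,\be_{\chi_1}(x)\,\be_{\chi_2}(y)\bigr)
\end{gather*}
has integral $0$ and satisfies $d\|\phi\|_{C^2}\ll dH\le\Lambda$. By \eqref{eq:sum} and Lemma \ref{th:configuration}, its mean over $Z_{\mathcal{J}}$ is at least $s_m/(\sqrt{2}D)$. Also $dH+\log\#Z_{\mathcal{J}}\ll\Lambda$. Hence Theorem \ref{th:equi} and Lemma \ref{th:configuration} give
\begin{gather*}
 \frac{s_m^2}{D^2}\ll\Lambda^6R^2\hh(P)+\frac{\Lambda^7}{\sqrt{Dm}}+\frac{\Lambda^7}{m}\Bigl(\frac{R}{D}+\frac{R}{U^3}\Bigr).
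\end{gather*}
We sum over $m\le 2R^2$, using $\sum m^{-1/2}\ll R$ and $\sum m^{-1}\ll\Lambda$, and obtain
\begin{gather*}
 \frac{1}{DR^2}\sum_ms_m^2\ll\Lambda^6DR^2\hh(P)+\frac{\Lambda^7\sqrt{D}}{R}+\frac{\Lambda^8}{R}+\frac{\Lambda^8D}{RU^3}.
\end{gather*}
By $R\ge\Lambda^9\sqrt{D}$ and $U^3=R^{3/2}\Lambda^{-9/2}$, the last three terms are at most $\Lambda^{-2}$, $\Lambda^{-1}$, and $\Lambda^{-10}$, respectively.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem $\ref{th:lehmer}$]
Lemmas \ref{th:fejer}, \ref{th:first}, and \ref{th:second} yield
\begin{gather*}
 \frac{1}{2}\le C\Bigl(\Lambda^6DR^2\hh(P)+\frac{1}{\Lambda}\Bigr),
\end{gather*}
where $C$ does not depend on $\Lambda_0$. Taking $\Lambda_0\ge 4C$, we obtain \eqref{eq:goal}. Since $R^2\le 4\Lambda^{18}D$ and $\Lambda\le\Lambda_0(dH+\log D)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:product}$]
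Fix an isogeny $(\pi_1,\ldots,\pi_g):B\to E^{(1)}\times\cdots\times E^{(g)}$ onto a product of elliptic curves, defined over a finite extension $K'$ of $K$. If $P$ is non-torsion, then so is some $\pi_i(P)$. This point has degree at most $D$ over $K'$. By ampleness, its N\'eron--Tate height is at most a fixed multiple of $\hh_B(P)$. It remains to apply Theorem \ref{th:lehmer} to $E^{(i)}$ over $K'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F.~Amoroso and S.~David, Minoration de la hauteur normalis\'ee dans un tore, \emph{J. Inst. Math. Jussieu} \textbf{2} (2003), 335--381.

\bibitem{AM} M.~Anderson and D.~W. Masser, Lower bounds for heights on elliptic curves, \emph{Math. Z.} \textbf{174} (1980), 23--34.

\bibitem{BP} M.~Baker and C.~Petsche, Global discrepancy and small points on elliptic curves, \emph{Int. Math. Res. Not.} (2005), no.~61, 3791--3834.

\bibitem{David} S.~David, Points de petite hauteur sur les courbes elliptiques, \emph{J. Number Theory} \textbf{64} (1997), 104--129.

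\bibitem{Elkies} N.~D. Elkies, Supersingular primes for elliptic curves over real number fields, \emph{Compositio Math.} \textbf{72} (1989), 165--172.

\bibitem{FR} C.~Favre and J.~Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} \textbf{335} (2006), 311--361.

\bibitem{Galateau} A.~Galateau, Le probl\`eme de Bogomolov effectif sur les vari\'et\'es ab\'eliennes, \emph{Algebra Number Theory} \textbf{4} (2010), 547--598.

\bibitem{HS} M.~Hindry and J.~H. Silverman, On Lehmer's conjecture for elliptic curves, in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Progr. Math. \textbf{91}, Birkh\"auser, 1990, 103--116.

\bibitem{LangFund} S.~Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{LangArakelov} S.~Lang, \emph{Introduction to Arakelov Theory}, Springer, 1988.

\bibitem{Laurent} M.~Laurent, Minoration de la hauteur de N\'eron--Tate, in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1981--82}, Progr. Math. \textbf{38}, Birkh\"auser, 1983, 137--151.

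\bibitem{Masser} D.~W. Masser, Counting points of small height on elliptic curves, \emph{Bull. Soc. Math. France} \textbf{117} (1989), 247--265.

\bibitem{Mello} J.~Mello, An elliptic Lehmer bound of exponent one at a supersingular prime, preprint (2026), arXiv:2611.32749.

\bibitem{Montgomery} H.~L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conf. Ser. in Math. \textbf{84}, Amer. Math. Soc., 1994.

\bibitem{Silverman} J.~H. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Grad. Texts in Math. \textbf{151}, Springer, 1994.

\bibitem{SUZ} L.~Szpiro, E.~Ullmo, and S.~Zhang, \'Equir\'epartition des petits points, \emph{Invent. Math.} \textbf{127} (1997), 337--347.

\bibitem{Yap} J.~W. Yap, Quantitative equidistribution of small points for canonical heights, preprint (2024), arXiv:2410.21679.

\bibitem{Yuan} X.~Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} \textbf{173} (2008), 603--649.

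\bibitem{Zhang} S.~Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
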